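\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rop}{Rop}

\title{Knotted local minimizers in the liquid drop model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

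\begin{abstract}
We consider the liquid drop energy in $\R^3$ for the Riesz kernels $|x|^{-s}$ with $2<s<3$, and for the screened Coulomb kernel in an explicit range of couplings. We prove that every knot type is realized, at every sufficiently large mass, by a solid torus which is an $L^1$-local minimizer. The radius of local minimality and the energy barrier are bounded below independently of the mass and of the knot, and the number of local minimizers grows at least exponentially in a power of the mass. For Riesz kernels the shape is determined on two scales. The cross-section is that of an optimal straight cylinder, and the core curve converges to a minimizer of O'Hara's knot energy.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the metastable shapes of a large liquid drop. For sets $\Om\subset\R^3$ of finite perimeter and prescribed mass $|\Om|=M$ we consider
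\begin{equation}\label{energy}
\E(\Om):=P(\Om)+\frac12\int_\Om\int_\Om G(|x-y|)\,dx\,dy .
\end{equation}
For $G(r)=1/r$ this is Gamow's model of the nucleus. It also fixes the shape of each droplet in the small volume fraction limit of diblock copolymers, with or without confinement \cite{ABCT,CP}. We treat two other standard families, the Riesz and the screened Coulomb (Yukawa) kernels:
\begin{itemize}
\item[(R)] $G(r)=r^{-s}$ with $2<s<3$;
\item[(Y)] $G(r)=\beta e^{-r}/(4\pi r)$ with $4<\beta\le12$.
\end{itemize}
The value $\beta=4$ is the critical coupling, at which the repulsion cancels the surface tension of a flat interface \cite{BDT,Peg}. In case (Y), $s$ will denote any fixed number in $(2,3)$.

\subsection*{Metastable drops}
The description of droplets in \cite{ABCT} rests on a dichotomy: a small drop is round, and a large drop breaks up. For global minimizers of the Coulomb energy this is now a theorem. Chodosh and Gianocca \cite{CG} proved that they are balls up to an explicit mass and do not exist beyond it; see \cite{GZ} for nearby exponents. For Riesz kernels, nonexistence at large mass is known when $s\le2$ \cite{FN,KM}, and the range (R) is open \cite{MPR}. For Yukawa kernels, Bronsard, Merlet and Pegon \cite{BMP} showed that minimizers need not be balls, by comparing the energy per unit mass of balls and long cylinders. Their argument does not identify the shape.

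Much less is known about local minimizers. Balls are locally minimizing up to a sharp mass, and unstable beyond it \cite{BC,BDT,FFMMM}. Non-spherical \emph{critical points} have been found by perturbation methods: branches bifurcating from balls \cite{DGM,Fr}, and, for the Coulomb kernel, tori \cite{RW}, Delaunay necklaces \cite{dPMZ} and double spheres \cite{dPFM}. In the plane, rings arise as minimizers in a large mass limit of a screened model \cite{MNS}. To our knowledge, no local minimizer of positive genus in $\R^3$ was known for any radial kernel.

We show that for (R) and (Y) a large drop need not break up, and that it can rest in the shape of any knot. To see why, let $f(a)$ be the energy per unit volume of an infinite cylinder of radius $a$. After a dilation we may assume that $f'(1)=0$, and we set $\lambda:=f(1)$. Let $\Om$ be the tube of radius one about a slowly bending closed curve $\Gamma$ of length $L=M/\pi$. Formally,
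\begin{equation}\label{ansatz}
\E(\Om)\simeq\lambda M+\frac{\pi^2}{2}\int_0^L\Big[\int_{|z|\le L/2}G(|\Gamma(t+z)-\Gamma(t)|)\,dz-\int_\R G(|z|)\,dz\Big]dt .
\end{equation}
For a fixed shape the correction is $O(L^{2-s})$, which tends to zero because $s>2$. Passing one strand through another, on the other hand, costs an energy of order one. So the knot type should be trapped, provided that the tube does not pinch off by the Plateau--Rayleigh instability. We will see that the repulsion suppresses this instability at exactly the radius which it selects.

All knot types $\cK$ below are tame. The \emph{ropelength} $\Rop(\cK)$ is the least length of a curve of type $\cK$ and reach at least one \cite{CKS}.

\begin{theorem}\label{thm:main}
Let $G$ be as in {\rm(R)} or {\rm(Y)}. There are constants $C_0,\eps_0,\eta_0>0$, depending only on $G$ and $s$, with the following property. For every knot type $\cK$ and every
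\[
M\ge C_0\Rop(\cK)^{s/(s-2)}
\]
there is a solid torus $\Om_M$ of class $C^2$ and mass $M$, with core of type $\cK$, such that:
\begin{itemize}
\item[(i)] $\E(\Om_M)\le\E(\Om)$ whenever $|\Om|=M$ and $|\Om\triangle\Om_M|\le\eps_0$;
\item[(ii)] on every $L^1$-continuous path of sets of mass $M$ which joins $\Om_M$ to a set of lower energy, the supremum of $\E$ is at least $\E(\Om_M)+\eta_0$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:count}
There is $c>0$ such that, for all large $M$, the energy $\E$ has at least $\exp(cM^{1-2/s})$ pairwise non-congruent local minimizers of mass $M$.
\end{corollary}

For Riesz kernels we also identify the shape of the knot. If $\gamma$ is a closed curve of length one, parametrized by arclength, its \emph{O'Hara energy} \cite{OH1} is
\[
\cO_s(\gamma):=\int_0^1\int_{-1/2}^{1/2}\Big(\frac1{|\gamma(t+z)-\gamma(t)|^s}-\frac1{|z|^s}\Big)dz\,dt .
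\]
For $2<s<3$ it attains its minimum $\cO_s(\cK)$ in every knot type \cite[Theorem 3.2]{OH2}, and the minimizers are smooth \cite{BR}. We normalize $G(r)=c_sr^{-s}$, with $c_s>0$ chosen so that $f'(1)=0$. Any other coefficient is reduced to this one by a dilation.

\begin{theorem}\label{thm:limit}
Let $G(r)=c_sr^{-s}$ with $2<s<3$, and fix $\cK$. The sets $\Om_M$ may be chosen so that, as $M\to\infty$,
\[
\E(\Om_M)=\lambda M+\frac{\pi^2c_s}{2}\Big(\frac M\pi\Big)^{2-s}\Big[\cO_s(\cK)-\frac{2^s}{s-1}\Big]+o(M^{2-s}).
\]
Moreover, $\Om_M$ is a tube about a curve $\Gamma_M$ of length $(1+o(1))M/\pi$, and its radius tends uniformly to one. After translation, rescaling to length one and passing to a subsequence, $\Gamma_M$ converges in $C^1$ to a minimizer of $\cO_s$ in $\cK$.
\end{theorem}

For the unknot the limit is a round circle \cite{ACFGH}.

\begin{remark}
These are statements about local minimizers. They do not decide whether global minimizers of large mass exist in case (R). They do show that nonexistence cannot be proved there by small perturbations alone. The unscreened Coulomb kernel is not covered, since $f\equiv\infty$ in that case.
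\end{remark}

Theorem \ref{thm:main} holds, with the same proof, for every kernel with the following properties.
\begin{itemize}
\item[(H1)] $G(r)=\int_0^\infty e^{-xr^2/2}\,d\nu(x)$ for a positive measure $\nu$. Moreover $G(r)\le Cr^{-s}$ for some $s\in(2,3)$, and $G(r)\le CG(r+10)$ for $r\ge1$.
\item[(H2)] $f'(1)=0$.
\item[(H3)] The unit cylinder is stable under axisymmetric perturbations, in the sense that the symbol \eqref{q1} satisfies $q(0,k)>0$ for all $k\in\R$.
\end{itemize}

\begin{proposition}\label{prop:kernels}
After a dilation, the kernels {\rm(R)} and {\rm(Y)} satisfy {\rm(H1)--(H3)}.
\end{proposition}

The main difficulty is that the energy is of order $M$, while the quantity which selects the knot tends to zero. Bending is a soft mode, so there is no spectral gap uniform in $M$, and the limiting sets are not compact. Our main tool is a lower bound for thin tubes (Proposition \ref{prop:lower}) whose constants do not depend on the length or the shape of the core. We pass from tubes to arbitrary sets by penalization and regularity theory, an idea which we take from \cite{AFM,CL}. Here it must be localized in order to be uniform in $M$.

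Section \ref{sec:cyl} treats the straight cylinder, and Section \ref{sec:tubes} the energy of thin tubes. Theorem \ref{thm:main} and Corollary \ref{cor:count} are proved in Section \ref{sec:exist}, and Theorem \ref{thm:limit} in Section \ref{sec:limit}. The Appendix contains the proof of Proposition \ref{prop:kernels}.

\section{The Stability of the Straight Cylinder}\label{sec:cyl}

From now on we assume (H1)--(H3) and work with the excess energy
\[
\F(\Om):=\E(\Om)-\lambda|\Om| .
\]
Constants $c,C$ depend only on $G$ and $s$, unless stated otherwise. We write $G(r)=g(r^2)$. By (H1), $g$ is positive, decreasing and convex, and
\begin{equation}\label{gder}
r^{2j}|g^{(j)}(r^2)|\le CG(r/\sqrt2)\le Cr^{-s},\qquad j=0,1,2,3 .
\end{equation}

Let $\D$ be the unit disc and $Z=\D\times\R$. The cylinder of radius $a$ has excess $\pi a^2(f(a)-\lambda)$ per unit length. By (H2) this vanishes to second order at $a=1$. Hence $Z$ is a critical point of $\F$ with zero excess, and its potential $v$ equals $\lambda-1$ on $\partial Z$.

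The Gaussian $e^{-xr^2/2}$ contributes to $f(a)$ the amount
\[
\frac{a^2}{2\pi}\sqrt{\frac{2\pi}x}\iint_{\D^2}e^{-xa^2|\xi-\xi'|^2/2}\,d\xi\, d\xi' .
\]
Differentiate at $a=1$. The integrand becomes $-x^{-1}$ times the planar Laplacian of the Gaussian, and two applications of the divergence theorem give the value $(2\pi/x)^{3/2}e^{-x}I_1(x)$. Here and below $I_m$ and $K_m$ are the modified Bessel functions. The perimeter contributes $2/a$ to $f(a)$, so (H2) says exactly that
\begin{equation}\label{prob}
d\PP(x):=\tfrac12(2\pi/x)^{3/2}e^{-x}I_1(x)\,d\nu(x)\quad\text{is a probability measure.}
\end{equation}

Next consider the set $\{r<1+\eps\varphi(\theta,t)\}$ in cylindrical coordinates, with $\varphi$ periodic in $t$. For a smooth kernel, the second derivative of $\F$ per period at $\eps=0$ is
\[
\int|\nabla\varphi|^2+\int(v-\lambda+\partial_rv)\varphi^2+\iint G\,\varphi\,\varphi',\qquad \partial_rv=-\int_{\partial Z}G\cos(\theta-\theta') .
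\]
For general $G$ we combine the last two terms and integrate against $\nu$. The bounds in the proof of Lemma \ref{lem:near} justify this differentiation under the integral sign. For $\varphi=\cos m\theta\cos kt$ the result is $q(m,k)\int\varphi^2$, where, with $\rho=2\sin(\theta/2)$,
\begin{align}
q(m,k)&=m^2+k^2-1+\int_0^{2\pi}\!\!\int_\R(\cos m\theta\cos kz-\cos\theta)\,g(\rho^2+z^2)\,dz\,d\theta\label{q1}\\
&=\int\Big\{m^2+k^2-1+2x\Big(e^{-k^2/2x}\frac{I_m(x)}{I_1(x)}-1\Big)\Big\}\,d\PP(x).\label{q2}
\end{align}

\begin{lemma}\label{lem:symbol}
We have $q(1,k)\ge ck^4/(1+k^2)$, and $q(m,k)\ge c(1+m^2+k^2)$ for $m=0$ and for $m\ge2$.
\end{lemma}

\begin{proof}
For $m=1$ the integrand in \eqref{q2} is $2x(e^{-w}-1+w)$ with $w=k^2/2x$. Since $e^{-w}-1+w\ge c\min\{w,w^2\}$, the first claim follows.

For $j\ge1$ the ratio $r=I_{j+1}/I_j$ solves $r'=1-r^2-(2j+1)r/x$. Put $w=(2j+1)/2x$. Then $r>1-w$ for small $x$. At a point where $r=1-w$ we would have $r'=w^2>w/x=(1-w)'$, so there is no first such point. Thus
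\[
2x(I_j-I_{j+1})<(2j+1)I_j\le(2j+1)I_1 .
\]
Summing over $j$ gives $2x(1-I_m/I_1)<m^2-1$ for $m\ge2$. Since also $2x(1-e^{-k^2/2x})I_m/I_1\le k^2$, the integrand in \eqref{q2} is positive for $m\ge2$.

By Fatou's lemma, $\liminf q/(m^2+k^2)\ge1$ as $m^2+k^2\to\infty$ with $m\ge1$. The same holds for $m=0$, because $q(0,k)\ge q(1,k)-1$. Continuity in $k$ and (H3) finish the proof.
\end{proof}

\section{The Energy of Thin Tubes}\label{sec:tubes}

Let $\Gamma$ be a closed $C^{1,1}$ curve of length $L$, parametrized by arclength, and put $D=D(t,z):=\Gamma(t+z)-\Gamma(t)$. We call $\Gamma$ \emph{$\delta$-straight} if
\[
|\Gamma''|\le\delta\qquad\text{and}\qquad|D|\ge\tfrac12\min\{|z|,1/\delta\}\quad\text{for }|z|\le L/2 .
\]
For $|z|\le1/\delta$ the second condition follows from the first. The first also gives $L\ge2\pi/\delta$. A curve of reach $\rho$ is $1/\rho$-straight (see \cite{CKS}).

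Identify $\R^2$ with $e_3^\perp$, and let $\RR(t)\in SO(3)$ be a parallel frame along $\Gamma$. Thus $\RR e_3=\tau:=\Gamma'$, and there is a curvature vector $\kappa(t)\in\R^2$ with $\tau'=\RR\kappa$ and $(\RR\xi)'=-(\kappa\cdot\xi)\tau$ for $\xi\in\R^2$. If $\vartheta$ denotes the integral of $|\kappa|$ between $t$ and $t+z$, then for $\xi,\xi'\in\R^2$
\begin{equation}\label{frame}
|\tau(t+z)-\tau(t)|\le\vartheta,\qquad|\xi\cdot(\RR(t)^T\RR(t+z)-I)\xi'|\le\vartheta^2|\xi||\xi'| .
\end{equation}

Write $\xi=|\xi|n_\theta$ with $n_\theta=(\cos\theta,\sin\theta)$. For a Lipschitz function $u(\theta,t)$, the tube $T(\Gamma,u)$ is the image of $Z$ under
\[
\Psi(\xi,t):=\Gamma(t)+\RR(t)\zeta,\qquad\zeta:=(1+u(\theta,t))\,\xi .
\]
We call it a \emph{$\delta$-tube} if $\Gamma$ is $\delta$-straight and $\|u\|_{W^{1,\infty}}\le\delta$, and we put $T(\Gamma):=T(\Gamma,0)$. The Jacobian of $\Psi$ is $J=(1+u)^2(1-\kappa\cdot\zeta)$, and
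\begin{equation}\label{area}
P(T(\Gamma,u))=\iint\Big[(u_\theta^2+(1+u)^2)\big(1-(1+u)\kappa\cdot n_\theta\big)^2+(1+u)^2u_t^2\Big]^{1/2}d\theta\,dt .
\end{equation}

The frame returns after one period rotated about $\tau$. So $(\kappa,u)$ is periodic up to a fixed rotation, which only shifts the frequencies $k$ in its Fourier expansion. All norms are taken over one period. We split $u=u^\perp+b(t)\cdot n_\theta$, where $u^\perp$ has no angular modes $m=\pm1$, and set
\[
\cN:=\|\kappa\|_{L^2}^2+\|u\|_{H^1}^2,\qquad[\kappa,u]^2:=\|u^\perp\|_{H^1}^2+\|\kappa+b''\|_{H^{-1}}^2 .
\]
The same tube has many cores. To first order, moving the core by $y$ changes $(\kappa,b)$ into $(\kappa+y'',b-y)$, and this leaves $[\kappa,u]$ unchanged. We begin by choosing a good core.

\begin{lemma}\label{lem:core}
There is an absolute constant $C_*$ such that, for small $\delta$, every $\delta$-tube $T(\Gamma_0,u_0)$ can be written as a $C_*\delta$-tube $T(\Gamma,u)$, where $\Gamma$ is $C^1$-close and isotopic to $\Gamma_0$, and
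\begin{equation}\label{gauge}
\|\kappa\|_{L^\infty}^2+\cN\le C_*[\kappa,u]^2 .
\end{equation}
\end{lemma}

\begin{proof}
\textit{\textbf{Step 1.}} Construction of $\Gamma$. Let $\Sigma$ be the boundary of the tube. Take equally spaced points $p_j\in\Gamma_0$, with spacing in $[1,2]$, and let the line $l_j$ attain
\[
X_j:=\min_l\int_{\Sigma\cap B_{10}(p_j)}(\dist(x,l)-1)^2\,d\mathcal H^2 .
\]
The tangent line at $p_j$ shows that $X_j\le C\delta^2$. Only the axis is at constant distance one from a piece of $\partial Z$, so by compactness $l_j$ is close to that tangent line.

Near the axis of $Z$, lines are graphs of affine maps $\ell:\R\to\R^2$. The derivative of $\dist(\cdot,l)$ on $\partial Z$ in the direction $\ell$ is $-\ell(t)\cdot n_\theta$, which depends injectively on $\ell$. So, for lines near the tangent line,
\[
|l-l'|\le C\|\dist(\cdot,l)-\dist(\cdot,l')\|_{L^2(\Sigma\cap B_5(p_j))},
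\]
where $|l-l'|$ is the norm of the difference of the affine maps. It follows that $l_j$ is within $C\delta$ of the tangent line, and that $|l_j-l_{j+1}|^2\le C(X_j+X_{j+1})$.

Write $l_{j+1}$ as the graph of an affine map over $l_j$, and multiply this map by a smooth step function rising between the projections of $p_j$ and $p_{j+1}$. These graphs join to form a smooth closed curve $\Gamma$, whose curvature on the $j$-th piece is at most $C|l_j-l_{j+1}|$. It is $C\delta$-close to $\Gamma_0$ in $C^1$, so the tube is a $C\delta$-tube about $\Gamma$. Since $u=\dist(\cdot,\Gamma)-1$ on $\Sigma$,
\begin{equation}\label{Xlow}
\|\kappa\|_{L^\infty}^2+\|\kappa\|_{L^2}^2+\|u\|_{L^2}^2\le C\sum_jX_j .
\end{equation}

\textit{\textbf{Step 2.}} Estimate of $X_j$. Let $S_j$ be a parameter interval of $\Gamma$, of length $30$, which covers $\Sigma\cap B_{10}(p_j)$. Put $\eps_j^2:=\|\kappa\|_{L^2(S_j)}^2+\|u\|_{L^2(S_j)}^2\le C\delta^2$. Work in the frame at the midpoint of $S_j$, and solve $y''=\kappa$ with zero data there. By \eqref{frame}, the point $\Psi(n_\theta,t)$ has transverse part $y(t)+(1+u)n_\theta+O(\eps_j^2)$ and axial part $t+O(\eps_j)$, with $t$ measured from the midpoint.

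Let $\ell$ be the best affine approximation of $y+b$ in $L^2(S_j)$, and let $l$ be its graph. Then $|\ell|\le C\eps_j$, and
\[
\dist(\Psi(n_\theta,t),l)-1=u^\perp+(y+b-\ell)\cdot n_\theta+O(\eps_j^2).
\]
Since $\|y+b-\ell\|_{L^2(S_j)}\le C\|\kappa+b''\|_{H^{-1}(S_j)}$, summing over $j$ gives
\[
\sum_jX_j\le C[\kappa,u]^2+C\delta^2\cN .
\]
Finally, $\|b'\|_{L^2}\le C(\|\kappa+b''\|_{H^{-1}}+\|\kappa\|_{L^2}+\|b\|_{L^2})$. Together with \eqref{Xlow}, these estimates give \eqref{gauge} for small $\delta$.
\end{proof}

We now expand the energy. A prime on $\Psi$, $J$, $\zeta$, $\RR$ or $u$ will mean evaluation at $(\xi',t+z)$. Define
\[
h(t,z):=\frac12\iint_{\D^2}g(|\Psi'-\Psi|^2)\,JJ'\,d\xi\,d\xi',\qquad
\F_R:=P-\lambda|T|+\int_0^L\!\!\int_{|z|\le R}h\,dz\,dt .
\]
Then $\F(T(\Gamma,u))=\F_{L/2}$. The densities depend only on $(\kappa,u)$, so $\F_R$ makes sense whether or not the curve with curvature $\kappa$ closes up. Let $Q_R(\kappa,u)$ be the coefficient of $\eps^2$ in $\F_R(\eps\kappa,\eps u)$, and let $\bar u(t)$ be the mean of $u(\cdot,t)$.

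\begin{lemma}\label{lem:near}
For $R\ge1$ there are constants $a_R$, $a_R'$, $C_R$ such that $|Q_R|\le C_R\cN$ and, if $\|\kappa\|_{L^\infty},\|u\|_{W^{1,\infty}}\le\delta$ with $\delta$ small depending on $R$,
\[
\Big|\F_R-a_RL-a_R'\int_0^L\bar u\,dt-Q_R\Big|\le C_R\,\delta\,\cN .
\]
\end{lemma}

\begin{proof}
We apply Taylor's formula to $\eps\mapsto\F_R(\eps\kappa,\eps u)$. For the volume and for \eqref{area} the bounds are immediate.

For the nonlocal term let $X=(\xi,t)$ and $X'=(\xi',t+z)$. Let $H$ be the sum of the mean of $|\kappa|+|u|+|\nabla u|$ on the segment $[X,X']$ and of its values at the two ends. We have
\[
d:=\RR(t)^T(\Psi'-\Psi)=\int_t^{t+z}\RR(t)^T\RR(\sigma)e_3\,d\sigma+\RR(t)^T\RR(t+z)\zeta'-\zeta .
\]
The $j$-th derivative in $\eps$ of $\RR(t)^T\RR(\sigma)$ is bounded by $\vartheta^j\le(|z|H)^j$. Also $|\nabla(u\xi)|\le C(|u|+|\nabla u|)$. Hence $|d|\ge\frac12|X-X'|$ and $|\partial_\eps^jd|\le C_R|X-X'|H^j$ for $j=1,2,3$. By \eqref{gder},
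\[
\big|\partial_\eps^j\big(g(|d|^2)JJ'\big)\big|\le C_R|X-X'|^{-s}H^j .
\]
Now $H\le C\delta$. Moreover $\iint_{|z|\le R}|X-X'|^{-s}H^2\le C_R\cN$: use Jensen's inequality, integrate in $X$ with $X'-X$ fixed, and recall that $s<3$. This bounds $Q_R$ and the remainder.

The first-order term is a linear functional of $(\kappa,u)$, invariant under rotations about the axis and under translations. It is therefore a multiple of $\int\bar u$.
\end{proof}

For large $|z|$ the bending angle need not be small, and we use the convexity of $g$ in place of Taylor's formula. Put $r_0^2:=z^2+|\xi'-\xi|^2$ and
\begin{equation}\label{Delta}
\Delta:=z^2-|D|^2=\frac12\iint_{[t,t+z]^2}|\tau(\sigma)-\tau(\sigma')|^2\,d\sigma\,d\sigma'\ge0 .
\end{equation}
Then $|\Psi'-\Psi|^2=r_0^2-\Delta+\Theta$, where $\Theta=\Theta_1+\Theta_2+\Theta_3$ and
\[
\Theta_1=2D\cdot(\RR'\zeta'-\RR\zeta),\quad\Theta_2=-2\zeta\cdot(\RR^T\RR'-I)\zeta',\quad\Theta_3=|\zeta'-\zeta|^2-|\xi'-\xi|^2 .
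\]
Suppose that $|z|\ge1$ and $\|\kappa\|_{L^\infty},\|u\|_{L^\infty}\le\frac14$. By \eqref{frame},
\begin{equation}\label{Theta}
|\Theta_1|\le C|z|\min\{\vartheta,1\},\quad|\Theta_2|\le C\min\{\vartheta^2,1\},\quad|\Theta_3|\le C(|u|+|u'|).
\end{equation}
We define
\[
W:=g(|\Psi'-\Psi|^2)-g(r_0^2)-g'(r_0^2)\,\Theta .
\]
Convexity of $g$, and the bounds $|\Psi'-\Psi|\le|D|+3$ and $|\Theta|\le C|z|$, give
\begin{equation}\label{Wlow}
W\ge|g'(r_0^2)|\,\Delta\ge0,\qquad W\ge G(|D|+3)-G(|z|)-C_1|z|^{-s-1}.
\end{equation}

\begin{lemma}\label{lem:far}
Under these assumptions,
\[
h(t,z)=h_0(z)+h_1(z)\big(\bar u(t)+\bar u(t+z)\big)+\frac12\iint_{\D^2}WJJ'+O\big(|z|^{-s}\omega(t,z)\big).
\]
Here $h_0(z)=\frac12\iint_{\D^2}g(r_0^2)$, $|h_1(z)|\le C|z|^{-s}$, and $\int_0^L\omega\,dt\le C(\|\kappa\|_{L^2}^2+\|u\|_{L^2}^2)$.
\end{lemma}

\begin{proof}
Let $\omega$ be the mean of $|\kappa|^2$ between $t$ and $t+z$, plus the values of $|\kappa|^2+\int u^2d\theta$ at these two points. Then $\vartheta^2\le z^2\omega$. We must integrate $(g(r_0^2)+g'(r_0^2)\Theta)JJ'$ over $\D^2$, and we use $|g'(r_0^2)|\le C|z|^{-s-2}$ together with \eqref{Theta}.

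The term with $\Theta_2$ is $O(|z|^{-s}\omega)$. In the term with $\Theta_1$, replacing $\zeta,\zeta',J,J'$ by $\xi,\xi',1,1$ produces an error of the same size. What remains is odd under $(\xi,\xi')\mapsto(-\xi,-\xi')$, so it integrates to zero.

Finally, $(g(r_0^2)+g'(r_0^2)\Theta_3)JJ'$ is a polynomial in the values of $u$ and $\kappa$, with coefficients $O(|z|^{-s})$. Its constant part gives $h_0$. By rotational symmetry its linear part gives the term with $h_1$. The rest contributes $O(|z|^{-s}\omega)$.
\end{proof}

Testing with $\kappa=0$ and constant $u$, and using (H2), we find
\[
a_R+\int_{|z|>R}h_0\,dz=0,\qquad a_R'+2\int_{|z|>R}h_1\,dz=0 .
\]
So the terms of order zero and one cancel, except for the range $|z|>L/2$, which is absent from a closed tube. Put
\[
\cW:=\frac12\int_0^L\!\!\int_{R<|z|\le L/2}\iint_{\D^2}WJJ',\qquad\mathcal T(L):=L\int_{|z|>L/2}h_0\,dz\le CL^{2-s}.
\]
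For $\delta$-tubes, with $\delta$ small depending on $R$, the last two lemmas give
\begin{equation}\label{expansion}
\big|\F-Q_R-\cW+\mathcal T(L)\big|\le(C_R\delta+CR^{1-s})\,\cN+CL^{3/2-s}\|u\|_{L^2}.
\end{equation}

\begin{lemma}\label{lem:Q}
For all large $R$ we have $Q_R\ge c[\kappa,u]^2-CR^{1-s}\cN$, with $c$ and $C$ independent of $R$.
\end{lemma}

\begin{proof}
The form $Q_R$ is invariant under translations, rotations and reflections. So it splits over the modes $(|m|,k)$, and $\kappa$ couples only to $b$. On $(\kappa,b)$ it acts as the same scalar form on each Cartesian component. Its symbol is continuous in $k$ and does not depend on $L$, so we may assume $k\ne0$. All formulas below are per unit length.

\textit{\textbf{Step 1.}} Dependence on $R$. Apply Lemma \ref{lem:far} to $(\eps\kappa,\eps u)$ and take the coefficient of $\eps^2$. In $W$ this coefficient is $|g'(r_0^2)|\Delta_2+\frac12g''(r_0^2)\dot\Theta^2$. Here $\dot\Theta$ is the first-order part of $\Theta$, and
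\[
\Delta_2=\frac12\iint_{[t,t+z]^2}\Big|\int_\sigma^{\sigma'}\kappa\Big|^2d\sigma\,d\sigma' .
\]
By \eqref{gder} and \eqref{Theta}, the term with $g''$ contributes $O(|z|^{-s}\omega)$. Hence, on a single mode, $Q_R$ has a limit $Q_\infty$ as $R\to\infty$, and for $R\ge1$
\begin{equation}\label{QR}
Q_R=Q_\infty-B_R(k)|\hat\kappa|^2+O(R^{1-s})(|\hat\kappa|^2+|\hat u|^2).
\end{equation}
Here
\[
B_R(k):=\int_R^\infty\mu(z)\,\frac{z^2}{k^2}\Big(1-\frac{\sin^2(kz/2)}{(kz/2)^2}\Big)dz,\qquad\mu(z):=\iint_{\D^2}|g'(r_0^2)| .
\]
In particular $0\le k^2B_R(k)\le CR^{1-s}$.

\textit{\textbf{Step 2.}} Identification of $Q_\infty$. If $|m|\ne1$, then $\kappa$ plays no role and $Q_\infty=\frac12q(|m|,k)\int u^2$.

For $|m|=1$ take $y=A\cos(kt)\,e_1$ and $\kappa=y''$, and let $b$ be parallel to $e_1$ with frequency $k$. The curve with curvature $\eps\kappa$ is planar and periodic along an axis, with period $2\pi/|k|+O(\eps^2)$. The corresponding tube is a graph over $\partial Z$. After rescaling the period, its height is $\eps(y+b)\cdot n_\theta+O(\eps^2)$ in $C^1$.

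Its excess per period is $\eps^2Q_\infty$ times the period, up to $o(\eps^2)$. Indeed, in this periodic situation $|\partial_\eps^j(\Psi'-\Psi)|\le C|X-X'|$ for all $z$, so we may differentiate under the integral sign. We can also compute the same excess in straight coordinates. There the excess and its first variation vanish at $Z$ for every period, so only the second variation appears at order $\eps^2$. Since $\hat\kappa-k^2\hat b=-k^2(\hat y+\hat b)$, we conclude that
\[
Q_\infty=\frac\pi2\,\frac{q(1,k)}{k^4}\,|\hat\kappa-k^2\hat b|^2 .
\]

\textit{\textbf{Step 3.}} Positivity. The modes $|m|\ne1$ are covered by \eqref{QR} and Lemma \ref{lem:symbol}. For $|m|=1$ we have
\[
B_R\,|\hat\kappa|^2\le B_R\,|\hat\kappa-k^2\hat b|^2+CR^{1-s}|\hat\kappa||\hat b| .
\]
It therefore suffices to show that, for all large $R$,
\begin{equation}\label{goal}
\frac\pi2\,\frac{q(1,k)}{k^4}-B_R(k)\ge\frac c{1+k^2}.
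\end{equation}
On $|k|\ge k_0$, for any fixed $k_0>0$, this follows from Lemma \ref{lem:symbol} and $k^2B_R\le CR^{1-s}$. If $\int_1^\infty z^4\mu\,dz<\infty$, then $B_R\to0$ uniformly, and \eqref{goal} holds for all $k$.

Suppose that this integral diverges. We use \eqref{QR} with $R=1$ and $b=0$. Since $Q_1$ is bounded, $\frac\pi2q(1,k)k^{-4}\ge B_1(k)-C$. The left side of \eqref{goal} is then at least
\[
B_1(k)-B_R(k)-C\ge c\int_1^{\min\{R,1/|k|\}}z^4\mu\,dz-C .
\]
This exceeds one for $|k|\le k_0$ and $R\ge1/k_0$, if $k_0$ is small enough.
\end{proof}

We now fix $R\ge8$ so large, and then $\delta_0$ so small, that the terms $(C_RC_*\delta_0+CR^{1-s})\cN$ in \eqref{expansion} and Lemma \ref{lem:Q} are absorbed by means of \eqref{gauge}. We treat the last term of \eqref{expansion} by Young's inequality. This proves our main estimate.

\begin{proposition}\label{prop:lower}
Every $\delta_0$-tube, written as $T(\Gamma,u)$ according to Lemma \ref{lem:core}, satisfies
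\[
\F(T(\Gamma,u))\ge c\big(\cN+\|\kappa\|_{L^\infty}^2\big)+\cW-\mathcal T(L)-CL^{3-2s}.
\]
\end{proposition}

Note that $L^{3-2s}=o(L^{2-s})$. The matching upper bound is simpler.

\begin{lemma}\label{lem:upper}
Let $\Gamma$ have reach at least $\rho\ge1/\delta_0$, and let $u=0$. Then
\begin{equation}\label{Wup}
W\le C|z|^{2-s}\rho^{-2}\quad(R<|z|\le\rho),\qquad W\le C\rho^{-s}\quad(\rho\le|z|\le L/2),
\end{equation}
and $\F(T(\Gamma))\le CL^2\rho^{-s}$.
\end{lemma}

\begin{proof}
In the first range $\Delta\le z^4\rho^{-2}$, $|\Theta|\le Cz^2\rho^{-1}$ and $|\Psi'-\Psi|\ge|z|/4$. Taylor's formula gives
\[
W\le C|z|^{-s-2}\Delta+C|z|^{-s-4}(\Theta-\Delta)^2\le C|z|^{2-s}\rho^{-2}.
\]
In the second range $|\Psi'-\Psi|\ge\rho/4$ and $|\Theta|\le C|z|$. The last claim follows from \eqref{expansion}, since $\cN\le L\rho^{-2}$ and $L\ge\rho$.
\end{proof}

\section{Regularity and Existence of Local Minimizers}\label{sec:exist}

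We minimize $\F$ in a class of sets which are close to a tube in every unit ball, and show that the minimum is attained in the interior of the class. Let $U(\Gamma):=\{\dist(\cdot,\Gamma)<3\}$, and put
\[
A_0:=1+2RG(3)+\int_\R G(4+|z|/2)\,dz+\int_{|z|>R}\big(G(|z|)+C_1|z|^{-s-1}\big)dz .
\]
Given $\cK$ and $\delta>0$, let $\cA$ be the class of sets $\Om$ of finite perimeter for which there is a $\delta$-straight curve $\Gamma$ of type $\cK$ with
\begin{itemize}
\item[(A1)] $\int_{|z|\le L/2}G(4+|D(t,z)|)\,dz\le A_0$ for all $t$;
\item[(A2)] $|(\Om\triangle T(\Gamma))\cap B_1(p)|\le\delta$ for all $p\in\R^3$;
\item[(A3)] $|\Om\setminus U(\Gamma)|\le1$.
\end{itemize}
By (H1), (A1) and (A3), the potential of $\Om\cup U(\Gamma)$ is bounded on $U(\Gamma)$ by a constant $A_1$ depending only on $G$ and $s$. We will choose $\Lambda$ large, then $\delta$ small, then $\eta$ small, and finally $C_0$ large. None of them will depend on $\cK$ or $M$.

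We use the following standard regularity result; see \cite[Theorems 21.14, 26.3 and 26.6]{Maggi} or \cite[Theorem 4.2]{AFM}.

\begin{proposition}\label{prop:reg}
Let $O\subset\R^3$ be open and $\Lambda'>0$. Suppose that $P(\Om_j;O)\le P(A;O)+\Lambda'|A\triangle\Om_j|$ whenever $A\triangle\Om_j\Subset O$. Suppose also that $\Om_j\to\Om_\infty$ in $L^1_{\rm loc}(O)$, where $\partial\Om_\infty$ is smooth in $O$. Then, on compact subsets of $O$, the boundaries $\partial\Om_j$ are eventually normal graphs over $\partial\Om_\infty$ of functions tending to zero in $C^{1,\alpha}$, for $\alpha<1/2$.
\end{proposition}

\begin{lemma}\label{lem:replace}
Let $\Lambda$ be large, and let $\delta$ be small depending on $\Lambda$. For every $\Om\in\cA$, with curve $\Gamma$, there is a $\delta_0$-tube $\Om^*$ about $\Gamma$ such that
\begin{equation}\label{replace}
\F(\Om^*)+\Lambda|\Om^*\triangle\Om|\le\F(\Om).
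\end{equation}
\end{lemma}

\begin{proof}
Write $T=T(\Gamma)$ and $U=U(\Gamma)$. Let $\Om^*$ minimize $\F(A)+\Lambda|A\triangle\Om|$ among subsets $A$ of $\Om\cup U$. Since $\Om\cup U$ has finite measure, a minimizer exists by the direct method. It satisfies \eqref{replace} because $\Om$ is admissible.

\textit{\textbf{Step 1.}} The set $\Om^*$ is close to $T$ in every unit ball. Fix $p\in\R^3$, and put $B_r=B_r(p)$ and $m(r):=|(\Om^*\triangle T)\cap B_r|$. Multiplying $\nabla\dist(\cdot,\Gamma)$ by a cut-off function gives a Lipschitz field $Y$ with $|Y|\le1$ and $|\operatorname{div}Y|\le C$, equal to the outer normal on $\partial T$. By the divergence theorem, for almost every $r$,
\[
P(T;B_r)\le P(\Om^*;B_r)+Cm(r)+m'(r).
\]
Compare $\Om^*$ with $(\Om^*\setminus B_r)\cup(T\cap B_r)$. The perimeter increases by at most $Cm+2m'$, and the other terms of $\F$ by at most $(A_1+\lambda)m$. The penalization increases by at most $-\Lambda m+2\Lambda|(\Om\triangle T)\cap B_r|$. If $\Lambda\ge C+A_1+\lambda+2$, minimality and (A2) give
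\[
m(r)\le m'(r)+C\Lambda\delta r^3\qquad\text{for a.e. }r\ge1 .
\]
Multiply by $e^{-r}$ and integrate over $(1,\infty)$. Since $m(r)\le Cr^3$, we obtain $m(1)\le C\Lambda\delta$.

\textit{\textbf{Step 2.}} The set $\Om^*$ is a tube. Put $\Lambda'=\Lambda+A_1+\lambda$. By minimality,
\[
P(\Om^*)\le P(A)+\Lambda'|A\triangle\Om^*|\qquad\text{whenever }A\setminus\Om^*\subset U .
\]
Taking $A=\Om^*\setminus B_r(p)$ and using the isoperimetric inequality, we get the usual lower density bound $|\Om^*\cap B_{1/2}(p)|\ge c(\Lambda')$ at every density point $p$ of $\Om^*$. By Step 1, for small $\delta$ there is no such point with $\dist(p,\Gamma)\ge2$.

Now take any sequence of such configurations with $\delta\to0$. Center each at an arbitrary point of its curve, with tangent $e_3$. The tubes $T$ converge locally to $Z$, and by Step 1 so do the sets $\Om^*$. Proposition \ref{prop:reg} applies inside $U$. It shows that $\Om^*=T(\Gamma,u)$ with $\|u\|_{W^{1,\infty}}\to0$.
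\end{proof}

The next lemma shows that sets of small excess lie well inside $\cA$.

\begin{lemma}\label{lem:interior}
There is $\eta>0$ such that the following holds for large $M$. Let $\Om\in\cA$ with $|\Om|=M$ and $\F(\Om)\le\eta$, and let $\Om^*$ be as in Lemma \ref{lem:replace}.
\begin{itemize}
\item[(a)] Every set $A$ of finite perimeter with $|A\triangle\Om|\le\delta/2$ belongs to $\cA$.
\item[(b)] There is a tube $\widetilde\Om\in\cA$ of mass $M$ with $\F(\widetilde\Om)\le\F(\Om)-|\Om^*\triangle\Om|$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\Om^*=T(\Gamma,u)$ with the new core given by Lemma \ref{lem:core}. This core has type $\cK$, and $L\ge cM$ by (A3). If $M$ is large depending on $\eta$, then \eqref{replace} and Proposition \ref{prop:lower} give
\begin{equation}\label{small}
\cN+\|\kappa\|_{L^\infty}^2+\cW+|\Om^*\triangle\Om|\le C\eta .
\end{equation}

We claim that $\Gamma$ is $\delta$-straight for small $\eta$. Its curvature is at most $C\sqrt\eta\le\delta$. Suppose that $|D(t,z)|<1/(2\delta)$ for some $1/\delta\le|z|\le L/2$. The curvature bound forces $|z|\ge c/\sqrt\eta$. By \eqref{Wlow}, we then have $W\ge\frac12G(5+1/(2\delta))$ for all pairs of parameters within distance one of $t$ and $t+z$. This contradicts $\cW\le C\eta$ when $\eta$ is small.

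Next, $G(4+|\Gamma(t_0)-y|)\le G(3+|\Gamma(t)-y|)$ for $|t-t_0|\le1$. Averaging over $t\in(t_0,t_0+1)$ and using \eqref{Wlow}, we get
\[
\int_{|z|\le L/2}G(4+|D(t_0,z)|)\,dz\le2RG(3)+\int_{|z|>R}\big(G(|z|)+C_1|z|^{-s-1}\big)dz+C\cW .
\]
So (A1) holds for small $\eta$. For $A$ as in (a), the estimate \eqref{small} gives
\[
|(A\triangle T(\Gamma))\cap B_1(p)|\le\delta/2+C\sqrt\eta,\qquad|A\setminus U(\Gamma)|\le\delta/2+C\eta .
\]
This proves (a).

For (b), fix a smooth bump function $\chi(t)\ge0$ supported in a unit interval. Choose $\sigma$ so that $\widetilde\Om:=T(\Gamma,u+\sigma\chi)$ has mass $M$. Then $|\sigma|\le C|\Om^*\triangle\Om|$. By \eqref{area} and the bound $A_1$ on the potential,
\[
\F(\widetilde\Om)\le\F(\Om^*)+C_2|\Om^*\triangle\Om| ,
\]
where $C_2$ does not depend on $\Lambda$. We take $\Lambda\ge C_2+1$ and use \eqref{replace}. Finally, $|\widetilde\Om\triangle\Om|\le C\eta$, so $\widetilde\Om\in\cA$ by (a).
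\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textit{\textbf{Step 1.}} An upper bound. Take a curve $\Gamma$ of type $\cK$, length $L=M/\pi$ and reach at least $\rho:=L/(2\Rop(\cK))$. Then $|T(\Gamma)|=M$. The assumption on $M$ gives
\[
\rho\ge cC_0,\qquad L^2\rho^{-s}\le CC_0^{2-s}.
\]
For large $C_0$ the curve is therefore $\delta$-straight. The integral in (A1) is at most $\int_\R G(4+|z|/2)\,dz+LG(\rho/2)\le A_0$. So $T(\Gamma)\in\cA$, and $\F(T(\Gamma))\le\eta/2$ by Lemma \ref{lem:upper}.

\textit{\textbf{Step 2.}} Minimization. Take a minimizing sequence for $\F$ among the sets of mass $M$ in $\cA$. By Lemma \ref{lem:interior}(b) we may assume that it consists of tubes, whose cores satisfy the conditions defining $\cA$. The cores have length at most $CM$. After translation and extraction, they converge in $C^1$ to a $\delta$-straight curve, which is embedded and of type $\cK$. The tubes are uniformly bounded and have bounded perimeter, so a subsequence converges in $L^1$ to a set $\Om_M$ of mass $M$. Conditions (A1)--(A3) pass to the limit. By lower semicontinuity $\Om_M$ is a minimizer, and $\F(\Om_M)\le\eta/2$.

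\textit{\textbf{Step 3.}} Local minimality. By Lemma \ref{lem:interior}(b), $\Om_M$ coincides with $\Om_M^*$ up to a null set. So it is a tube with core of type $\cK$. Part (a) of the same lemma gives (i) with $\eps_0=\delta/2$. The boundary is of class $C^{1,\alpha}$, and its mean curvature equals a constant minus the potential of $\Om_M$. This potential is H\"older continuous, so the boundary is of class $C^2$ by Schauder estimates.

For (ii) put $\eta_0=\eta/2$, and consider a path from $\Om_M$ along which $\E<\E(\Om_M)+\eta_0$. Then $\F\le\eta$ on the path. Divide it into steps of $L^1$-diameter less than $\delta/2$. By Lemma \ref{lem:interior}(a), the whole path stays in $\cA$, where $\E\ge\E(\Om_M)$. So it cannot reach a set of lower energy.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
Up to mirror image, there are at least $c2^n$ two-bridge knots with crossing number $n$, for large $n$ \cite{ES}. Each is the plat closure of a four-strand braid with $O(n)$ crossings. Each crossing can be drawn with reach one and bounded length, so the ropelength is at most $Cn$. Apply Theorem \ref{thm:main} with $n$ a small multiple of $M^{1-2/s}$. Congruent solid tori have cores of the same type up to mirror image, and the claim follows.
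\end{proof}

\section{Convergence to O'Hara Minimizers}\label{sec:limit}

In this section $G(r)=c_sr^{-s}$. Since $h_0(z)\sim\frac{\pi^2}2G(|z|)$ for large $|z|$,
\begin{equation}\label{tail}
\mathcal T(L)=\frac{\pi^2c_s}2\,\frac{2^s}{s-1}\,L^{2-s}(1+o(1)).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Let $\Om_M$ be the minimizers constructed in Section \ref{sec:exist}.

\textit{\textbf{Step 1.}} The upper bound. Let $\gamma$ be a smooth minimizer of $\cO_s$ in $\cK$. Put $L=M/\pi$ and $\Gamma(t)=L\gamma(t/L)$. The reach of $\Gamma$ is a fixed multiple of $L$, so $T(\Gamma)\in\cA$ for large $M$. Also $\cN=O(L^{-1})=o(L^{2-s})$. For $z\ne0$,
\[
L^sW(Lt,Lz)\longrightarrow c_s\big(|\gamma(t+z)-\gamma(t)|^{-s}-|z|^{-s}\big).
\]
By \eqref{Wup} the left side is at most $C|z|^{2-s}$, which is integrable. Dominated convergence, \eqref{expansion} and \eqref{tail} give
\begin{equation}\label{upper}
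\F(\Om_M)\le\frac{\pi^2c_s}2\Big(\frac M\pi\Big)^{2-s}\Big[\cO_s(\cK)-\frac{2^s}{s-1}+o(1)\Big].
\end{equation}

\textit{\textbf{Step 2.}} Compactness. Write $\Om_M=T(\Gamma_M,u)$ as in Lemma \ref{lem:core}, and let $L$ now be the length of $\Gamma_M$, which is comparable to $M$. Proposition \ref{prop:lower} and \eqref{upper} give
\[
\cN+\|\kappa\|_{L^\infty}^2+\cW\le CL^{2-s}.
\]
Since $u$ is uniformly Lipschitz, it follows that $u\to0$ and $J\to1$ uniformly. Hence $M/L\to\pi$.

For $|z|>R$ we have $W\ge c|z|^{-s-2}\Delta$ by \eqref{Wlow}. For $|z|\le R$ we have $\Delta\le z^2\vartheta^2$ and $\int_0^L\vartheta^2dt\le z^2\|\kappa\|_{L^2}^2$. Therefore
\[
\int_0^L\!\!\int_{|z|\le L/2}\frac{\Delta}{|z|^{s+2}}\,dz\,dt\le CL^{2-s}.
\]
Insert \eqref{Delta} and exchange the order of integration. A pair $\sigma,\sigma'$ at distance $w\le L/8$ lies in $[t,t+z]$ for a set of $(t,z)$ of measure at least $2w^2$ with $z\in[2w,4w]$. For $\gamma_M(t):=\Gamma_M(Lt)/L$ we thus obtain
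\[
\iint_{|\sigma-\sigma'|\le1/8}\frac{|\gamma_M'(\sigma)-\gamma_M'(\sigma')|^2}{|\sigma-\sigma'|^s}\,d\sigma\,d\sigma'\le C .
\]
So $\gamma_M'$ is bounded in $H^{(s-1)/2}$, which embeds into $C^{0,(s-2)/2}$. After translation and extraction, $\gamma_M\to\gamma_\infty$ in $C^1$.

\textit{\textbf{Step 3.}} The lower bound. Both inequalities in \eqref{Wlow}, together with Fatou's lemma, give
\[
\liminf L^{s-2}\,\cW\ge\frac{\pi^2c_s}2\,\cO_s(\gamma_\infty).
\]
By Proposition \ref{prop:lower}, \eqref{tail} and \eqref{upper}, it follows that $\cO_s(\gamma_\infty)\le\cO_s(\cK)$. A double point would make $\cO_s(\gamma_\infty)$ infinite, because $s>2$. So $\gamma_\infty$ is embedded, and by the $C^1$ convergence it has type $\cK$. Hence it is a minimizer, and the lower bound matches \eqref{upper}. Since this applies to every subsequence, the expansion of $\E(\Om_M)$ holds as $M\to\infty$.
\end{proof}

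\section{Appendix}

We prove Proposition \ref{prop:kernels}. Condition (H1) is clear from the formulas for $\nu$ given below. By \eqref{q2}, $q(0,k)=\int S\,d\PP$, where
\[
S(x):=k^2-1-2x+2x\,r(x)\,e^{-k^2/2x},\qquad r:=I_0/I_1 .
\]
We use the standard facts that $xr(x)$ is increasing, that $xr(x)>2$, and that
\begin{equation}\label{I1}
\tfrac x2e^{-x}\le e^{-x}I_1(x)\le\tfrac x2 .
\end{equation}
Minimizing over $k^2$ gives
\begin{equation}\label{Slow}
S(x)\ge2x\log r(x)-1\ge\sigma(x):=2x\log(2/x)-1 .
\end{equation}
We claim that
\begin{equation}\label{Spos}
S(x)>0\qquad\text{for }x\ge\tfrac14 .
\end{equation}
Let $\psi=\log r-w$ with $w=1/(2x)$. Then $\psi(\frac14)>\log8-2>0$. Since $r'=1-r^2+r/x$, at any zero of $\psi$ with $x\ge\frac14$ we would have $\psi'=2(w+w^2-\sinh w)$. This is positive for $0<w\le2$. So $\psi$ has no such zero, which proves \eqref{Spos}.

\subsection*{The Riesz kernels}
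Here $d\nu$ is proportional to $x^{s/2-1}dx$, and $f(a)=2/a+\mathrm{const}\cdot a^{3-s}$. So (H2) holds after a dilation, and $d\PP$ is proportional to
\[
x^{(s-2)/2}\,d\PP_2,\qquad d\PP_2:=x^{-3/2}e^{-x}I_1(x)\,dx .
\]
The factor $x^{(s-2)/2}$ is increasing. This allows a comparison with the exponent $s=2$.

\emph{The case $|k|\le1$.} Let $x\le\frac14$ and $w=k^2/2x$. If $w\le1$, then
\[
S(x)\ge-1-\tfrac12(1-w)+4e^{-w}\ge4/e-1>0 .
\]
So $w>1$ at any zero of $S$, and at such a zero $S'\ge-2+(1-k^2+2x)w/x>0$. In view of \eqref{Spos}, either $S>0$ everywhere, or $S$ changes sign exactly once, from negative to positive. It therefore suffices to prove that $\int S\,d\PP_2>0$. Equivalently, we need $q(0,k)>0$ for the kernel $c_2r^{-2}$, for which \eqref{q1} and \eqref{q2} also agree.

Since $\iint_{\D^2}|\xi-\xi'|^{-1}=16\pi/3$, this kernel has $f(a)=2/a+8\pi c_2a/3$. Hence $c_2=3/(4\pi)$, and \eqref{q1} becomes
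\[
q(0,k)=k^2+2-\frac34\int_0^{2\pi}\frac{1-e^{-|k|\rho}}\rho\,d\theta .
\]
Thus $q(0,0)=2$. Otherwise put $|k|=\cos\phi$ with $0\le\phi<\pi/2$. The inequality $1-e^{-y}<y/(1+y/2)$ for $y>0$ gives
\[
q(0,k)>2+\cos^2\phi-3\phi\cot\phi ,
\]
where $\phi\cot\phi=1$ at $\phi=0$. The right side is nonnegative, because $2\tan\phi+\sin\phi\cos\phi-3\phi$ vanishes at zero and has derivative $2(\cos\phi-\sec\phi)^2$.

\emph{The case $|k|\ge1$.} Now $S\ge-2x$. By \eqref{Spos}, it suffices to show that the negative part of $S$ on $(0,\frac14)$ has smaller $\PP_2$-integral than $S$ has on $(\frac14,\infty)$. Substitute $x=p^2$, and use \eqref{I1} and \eqref{Slow}. Since $\sigma$ increases on $(0,\frac14)$, the first integral is at most
\[
\int_0^{0.4}2p^2\,dp+0.1\,|\sigma(0.16)|<0.063 .
\]
The second is at least $\int_{0.6}^1e^{-p^2}\sigma(p^2)\,dp$. This integrand is log-concave as a function of $p^2$, hence unimodal. At $p=0.6,\,0.7,\,0.8,\,0.9,\,1$ it exceeds $0.16,\,0.23,\,0.24,\,0.20,\,0.14$ respectively. The second integral is therefore at least $0.073$, and (H3) holds.

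\subsection*{The screened Coulomb kernels}
A dilation by $a$ turns (Y) into $\beta a^3e^{-ar}/(4\pi r)$, for which
\[
d\nu=\frac{\beta a^3}{4\pi\sqrt{2\pi}}\,x^{-1/2}e^{-a^2/2x}\,dx .
\]
We use Macdonald's formula \cite[\S13.7]{Watson},
\[
I_1(a)K_1(a)=\frac12\int_0^\infty e^{-a^2/2x}e^{-x}I_1(x)\,\frac{dx}x .
\]
It turns \eqref{prob} into the equation $-a^2(I_1K_1)'(a)=2/\beta$. The left side equals $0.156\ldots<\frac16$ at $a=1$, and it tends to $\frac12$ as $a\to\infty$. So for $4<\beta\le12$ there is a solution $a\ge1$, and (H2) holds.

Now $d\PP$ is proportional to $x^{-2}e^{-a^2/2x}e^{-x}I_1(x)\,dx$. Since $e^{-(a^2-1)/2x}$ is nondecreasing in $x$, it suffices to compare the two sides of $x=\frac14$ for $a=1$. We have $S\ge-1$ on $(0,\frac14)$, so the negative part contributes at most
\[
\frac12\int_0^{1/4}e^{-1/2x}\,\frac{dx}x=\frac12\int_2^\infty e^{-w}\,\frac{dw}w<0.025 .
\]
On $[\frac12,1]$ we have $\sigma\ge2\log2-1$ and $x+1/(2x)\le\frac32$. So the positive part contributes at least
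\[
\tfrac12e^{-3/2}(2\log2-1)\log2>0.029 .
\]
This proves (H3), and completes the proof of Proposition \ref{prop:kernels}. \qed

\end{document}
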